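\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Singularities of pinched inverse curvature flows]{Singularities of pinched hypersurfaces under inverse curvature flows in space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study strictly convex hypersurfaces of dimension $n$ expanding in a space form with speed $F^{-\alpha}$, where $F$ is a smooth, symmetric, increasing function of the principal curvatures, homogeneous of degree one. The flow is known to stay smooth under various concavity conditions on $F$, and no such condition is needed when $n=2$. We show that for $n\geq5$ concavity cannot simply be dropped, even when a pinching estimate holds. Every $F$ can be changed in an arbitrarily narrow cone around the umbilic ray so that some hypersurfaces close to a sphere become singular in finite time, while their principal curvatures stay almost constant. For $n=5$ this happens for an open set of initial hypersurfaces. The proof also gives finite time singularities for a smooth uniformly parabolic equation $u_t=G(D^2u)$.
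\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be the simply connected space form of dimension $n+1$ and sectional curvature $K_N\in\{0,-1,1\}$, and let $X_0:M^n\to N$ embed a closed strictly convex hypersurface $M_0$. This paper concerns the regularity of the inverse curvature flow
\begin{equation}\label{flow}
 \frac{\partial X}{\partial t}=F(\mathcal W)^{-\alpha}\nu,\qquad X(\cdot,0)=X_0 .
\end{equation}
Here $\alpha>0$, $\nu$ is the outward normal, $\mathcal W=(h_i^j)$ is the Weingarten map of $M_t=X(M^n,t)$, and $F(\mathcal W)=f(\kappa)$ is a function of the principal curvatures $\kappa_1\leq\dots\leq\kappa_n$.

\begin{assump}\label{assum}
The function $f$ is defined on the cone $\Gamma_+=\{\kappa\in\R^n:\kappa_i>0\}$, and
\begin{itemize}
\item[(i)] $f$ is smooth, positive and symmetric;
\item[(ii)] $\partial f/\partial\kappa_i>0$ for every $i$;
\item[(iii)] $f$ is homogeneous of degree one, with $f(1,\dots,1)=n$.
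\end{itemize}
\end{assump}

These conditions make \eqref{flow} parabolic. The global theory adds a condition on the second derivatives of $f$. In Euclidean space, Gerhardt \cite{G90,G14} and Urbas \cite{U90} proved smooth convergence to a sphere for concave $f$ vanishing on the boundary of its cone of definition. Urbas \cite{U91} treated convex hypersurfaces when $f$ is inverse concave, meaning that $f_*(\kappa)=f(\kappa_1^{-1},\dots,\kappa_n^{-1})^{-1}$ is concave. For hyperbolic space and the sphere see \cite{G11,G15,MS,Sch}. Wei \cite{Wei} proved the pinching estimate
\begin{equation}\label{pinch}
 \kappa_n\leq C\kappa_1
\end{equation}
in all three space forms, when $f_*$ is concave and vanishes on $\partial\Gamma_+$, and $\alpha\leq1$ (with $\alpha=1$ in the sphere). He then used it to show that the flow stays smooth. In each of these works, the concavity of $f$ or $f_*$ is what allows the Krylov--Evans theorem to turn a curvature bound into higher regularity.

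For $n=2$ the extra condition is unnecessary. Li, Wang and Wei \cite{LWW} removed it by combining a pinching estimate with Andrews' regularity theorem in two space variables \cite{A04}. It is natural to ask whether the same is true in higher dimensions, and in particular whether a solution which satisfies \eqref{pinch} and has controlled speed must remain smooth. The examples in \cite{AMZ,KS} do not decide this, because pinching fails in them. Our main result gives a negative answer for all $n\geq5$.

\begin{thm}\label{main}
Let $n\geq5$, $\alpha>0$ and $\eta>0$. Let $f_0$ satisfy Assumption \ref{assum}, and let $S\subset N$ be a geodesic sphere with principal curvatures $k>0$. There is a function $f$ satisfying Assumption \ref{assum}, with
\[
 f=f_0\ \text{ wherever }\kappa_n\geq(1+\eta)\kappa_1,\qquad
 \tfrac1{10}\leq\partial f/\partial\kappa_i\leq10\ \text{ wherever }f\neq f_0,
\]
and there is a nonempty set $\mathcal U$ of smooth strictly convex hypersurfaces, $\eta$-close to $S$ in $C^2$, with the following property. For every $M_0\in\mathcal U$, the maximal smooth solution $M_t$, $t\in[0,T)$, of \eqref{flow} satisfies
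\begin{itemize}
\item[(i)] $T<\eta$;
\item[(ii)] $|\kappa_i-k|\leq\eta$ and $\kappa_n\leq(1+\eta)\kappa_1$ for all $t\in[0,T)$;
\item[(iii)] $\limsup_{t\to T}\max_{M_t}|\nabla\mathcal W|=\infty$.
\end{itemize}
If $n=5$, then $\mathcal U$ is open in the $C^2$ topology. If $n\geq6$, it is open among the hypersurfaces invariant under a standard action of $SO(n-4)$.
\end{thm}

Since $f=f_0$ near $\partial\Gamma_+$ away from the origin, no condition on the boundary behavior of $f$ can replace concavity. In dimension five the singularity cannot be removed by perturbing the initial hypersurface.

The singularity is modelled on
\[
 w(x)=P(x)/|x|,\qquad x\in\R^5,
\]
where $P$ is Cartan's isoparametric cubic. This function is $C^{1,1}$ but not $C^2$. Nadirashvili, Tkachev and Vl\u{a}du\c{t} \cite{NTV} discovered that it solves a uniformly elliptic Hessian equation, following the first nonclassical solutions of Nadirashvili and Vl\u{a}du\c{t} \cite{NV}. A stationary singular solution does not by itself show that singularities can form from smooth data. For that we need it to be stable. In Section \ref{sec:pre} we find an explicit equation
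\begin{equation}\label{G0}
 G_0(D^2w)=0,\qquad G_0(M)=\tr M+\tr\psi(M),
\end{equation}
with $\psi$ a bounded nondecreasing function of one variable, for which we can prove the following.

\begin{thm}\label{stable}
Let $G:\Sym(5)\to\R$ be $C^1$, uniformly elliptic, orthogonally invariant, and equal to $G_0$ on $\{|M|\leq20\}$. There is $\delta_0>0$ such that no function $u\in C^2(B_1)$ satisfies
\[
 |u-w|\leq\delta_0\quad\text{and}\quad|G(D^2u)|\leq\delta_0\qquad\text{in }B_1 .
\]
\end{thm}

No symmetry of $u$ is assumed. The proof, in Section \ref{sec:stable}, shows that every solution of the linearized equation agrees, to order higher than two at the origin, with one coming from a rigid motion and an affine function. We then iterate over scales. The compactness argument follows Savin \cite{Sav}, and the use of integrable linearized solutions goes back to Allard and Almgren \cite{AA}.

Theorem \ref{main} is deduced in Section \ref{sec:flow}. A flow which starts from a smoothing of $w$ stays uniformly close to $w$, and its speed becomes almost constant. If it were still smooth, it would contradict Theorem \ref{stable}. The same argument applies to the model equation.

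\begin{cor}\label{flat}
For $n\geq5$ there are a smooth orthogonally invariant $\widehat G:\Sym(n)\to\R$ with $\frac12I\leq D\widehat G\leq10I$, and smooth periodic initial data, such that the solution of $u_t=\widehat G(D^2u)$ ceases to be smooth in finite time while $u_t$ and $D^2u$ stay bounded. For $n=5$ this holds for a $C^2$-open set of smooth initial data.
\end{cor}

The closest earlier result known to us is due to Silvestre \cite{Sil}, who gave a solution of a fully nonlinear uniformly parabolic equation with an isolated singularity, verified with the help of a numerical computation. Our proofs use no numerics.

\begin{rem}
Suppose that $f_0$ and $\alpha$ satisfy the hypotheses of \cite{Wei}. The proof there that $\kappa_1\geq CF$ is preserved uses inverse concavity only at points where equality holds. For small $C$ such points lie in the interior of $\{f=f_0\}$. So for the function $f$ of Theorem \ref{main}, the estimate \eqref{pinch} holds for \emph{every} strictly convex solution, and yet some solutions become singular.
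\end{rem}

\begin{rem}
Concavity can be avoided under a pinching condition that depends on the second derivatives of $f$; see \cite{AM} for contracting flows. Theorem \ref{main} shows that for \eqref{flow} a pinching constant depending only on the ellipticity is not enough. We do not settle the dimensions $n=3,4$, where a singularity of the kind used here would require a new nonclassical solution of an elliptic equation.
\end{rem}

\section{Preliminaries}\label{sec:pre}

We use the following standard facts \cite{GT,Lieb}. Strong solutions of linear uniformly elliptic or parabolic equations in nondivergence form, with bounded measurable coefficients, obey the maximum principle. Their interior H\"older norms are bounded in terms of the suprema of the solution and of the right-hand side (Krylov--Safonov). If the coefficients and the right-hand side are H\"older continuous, the Schauder estimates hold.

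\subsection{The Cartan cubic}
Identify $\R^5$ with the traceless symmetric $3\times3$ matrices, with $|x|^2=\tr x^2$. The group $SO(3)$ acts by conjugation, and every $x\neq0$ has the form $g\cdot x_0(r,\theta)$, where
\[
 x_0(r,\theta)=\frac{r\cos\theta}{\sqrt2}\diag(1,-1,0)+\frac{r\sin\theta}{\sqrt6}\diag(1,1,-2),\qquad|\theta|\leq\frac\pi6 .
\]
The Cartan cubic is $P=3\sqrt6\det x=r^3\sin3\theta$, so that $w=r^2\sin3\theta$. For $|\theta|<\pi/6$ the stabilizer of $x_0$ is the group $\mathcal K$ of the four diagonal matrices in $SO(3)$.

Put $\theta_1=\theta+\pi/3$, $\theta_2=\theta-\pi/3$ and $\theta_3=\theta$. Let $e_j$ be a unit off-diagonal matrix whose $j$th row and column vanish, transported along the orbit by $g$. A rotation by the angle $t$ about the $j$th axis moves $x_0$ through the angle $2t$ on a circle of radius $r\cos\theta_j$ tangent to $e_j$. If $X_j$ is the corresponding left-invariant vector field on $SO(3)$, it follows that
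\begin{equation}\label{orbit}
 D^2\phi(e_j,e_j)=\frac{\phi_r}{r}-\tan\theta_j\,\frac{\phi_\theta}{r^2}+\frac{X_j^2\phi}{4r^2\cos^2\theta_j}
\end{equation}
for every $C^2$ function $\phi$. We have $\sum_j\tan\theta_j=3\tan3\theta$, and the volume element of $\mathbb S^4$ is a constant multiple of $\cos3\theta\,d\theta\,dg$.

\subsection{An explicit Hessian equation}
Let $\mu(\sigma)=3\sigma+4\sigma^3$, and define $\psi:\R\to\R$ by
\[
 \psi(\mu(\sigma))=8(3\sigma-4\sigma^3)\quad\text{for }|\sigma|\leq\tfrac12,\qquad \psi(\lambda)=\pm8\quad\text{for }\pm\lambda\geq2 .
\]
Then $\psi'(\mu(\sigma))=8(1-4\sigma^2)/(1+4\sigma^2)$ for $|\sigma|\le\frac12$. So $\psi$ is odd and $C^{1,1}$, with $|\psi|\leq8$ and $0\leq\psi'\leq8$. The operator $G_0$ in \eqref{G0} is $C^1$, and its derivative $DG_0(M)=I+\psi'(M)$ is Lipschitz in $M$.

\begin{lem}\label{lem:w}
On $\R^5\setminus\{0\}$ we have $|D^2w|\leq16$, $G_0(D^2w)=0$, and
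\[
 DG_0(D^2w)=I+c\,e_3\otimes e_3,\qquad c=8\,\frac{1-4\sin^2\theta}{1+4\sin^2\theta}.
\]
\end{lem}

\begin{proof}
By continuity we may take $|\theta|<\pi/6$. The group $\mathcal K$ fixes the diagonal matrices and acts on $e_1,e_2,e_3$ by three different nontrivial characters. Hence $D^2w$ splits into a $2\times2$ block and three eigenvalues, which by \eqref{orbit} are $\mu_j=2\sin3\theta-3\cos3\theta\tan\theta_j$. The triple angle formulas give $\mu_3=\mu(\sin\theta)\in(-2,2)$, and
\[
 \mu_1=\mu(\sin(\theta-2\pi/3))\in[-7,-2],\qquad \mu_2=\mu(\sin(\theta+2\pi/3))\in[2,7].
\]
With $h=\sin3\theta$, the block is $\left(\begin{smallmatrix}2h&3\cos3\theta\\3\cos3\theta&-7h\end{smallmatrix}\right)$. Its characteristic polynomial $\lambda^2+5h\lambda-9-5h^2$ equals $-5(1\mp h)^2$ at $\lambda=\pm2$ and is nonnegative at $\lambda=\pm7$. So it has one root in $[-7,-2]$ and one in $[2,7]$.

The values of $\psi$ at the four eigenvalues other than $\mu_3$ therefore cancel, and $\psi'$ vanishes at them. Finally, $\Delta w=-5h+6h-9h=-8h=-\psi(\mu_3)$.
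\end{proof}

\subsection{Evolution equations}
Write $\Phi=-F^{-\alpha}$, so that $\Phi'>0$ and $\Phi''<0$ as functions of $F$. Dots denote derivatives of $F$ with respect to $\mathcal W$. Along \eqref{flow} we have (see \cite[\S2]{Wei})
\begin{align}
 \partial_t\Phi&=\Phi'\dot F^{ij}\nabla_i\nabla_j\Phi+\Phi\Phi'\dot F^{ij}(h_i^kh_{kj}+K_Ng_{ij}),\label{ev:speed}\\
 \partial_th_i^j&=\Phi'\dot F^{kl}\nabla_k\nabla_lh_i^j+\Phi'\ddot F^{kl,pq}\nabla_ih_{kl}\nabla^jh_{pq}+\Phi''\nabla_iF\nabla^jF+Z_i^j,\label{ev:h}
\end{align}
where $Z$ is a polynomial in $\mathcal W,F,\dot F,\Phi,\Phi'$ and $K_N$.

Suppose that $M_t$ is the normal graph of a $C^1$-small function $\rho$ over the sphere $S$. In Fermi coordinates, with derivatives taken on $S$,
\begin{equation}\label{graph}
 \mathcal W=kI+O(E)-(I+O(E))\nabla^2\rho,\qquad
 \partial_t\rho=(1+O(|\nabla\rho|^2))F^{-\alpha},
\end{equation}
where $E=|\rho|+|\nabla\rho|^2$.

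\section{Stability of the singular solution}\label{sec:stable}

By Lemma \ref{lem:w}, the linearization of \eqref{G0} at $w$ is
\[
 L\phi=\Delta\phi+c\,D^2\phi(e_3,e_3).
\]
Its coefficients are homogeneous of degree zero and locally Lipschitz away from the origin. With $s=\log r$ and $b=3+c$, formula \eqref{orbit} gives
\begin{equation}\label{L}
 r^2L\phi=\phi_{ss}+b\phi_s+p^{-1}(p\phi_\theta)_\theta+\sum_jB_jX_j^2\phi,
\end{equation}
where
\[
 p=\cos3\theta\,\exp\Big(-\int_0^\theta c(\vartheta)\tan\vartheta\,d\vartheta\Big),\qquad
 B_1=\frac1{4\cos^2\theta_1},\quad B_2=\frac1{4\cos^2\theta_2},\quad B_3=\frac{1+c}{4\cos^2\theta}.
\]
For functions on $\mathbb S^4$ we define symmetric bilinear forms by
\begin{gather*}
 \langle\zeta,\zeta\rangle=\|\zeta\|^2=\int\zeta^2p\,d\theta\,dg,\qquad
 \mathcal E(\zeta,\zeta)=\int\Big(\zeta_\theta^2+\sum_jB_j(X_j\zeta)^2\Big)p\,d\theta\,dg,\\
 Q_\beta(\zeta,\zeta)=\mathcal E(\zeta,\zeta)-\beta\langle(\beta+b)\zeta,\zeta\rangle .
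\end{gather*}
The measure has a positive Lipschitz density on $\mathbb S^4$, and $\mathcal E$ is uniformly elliptic with Lipschitz coefficients. If $L\phi=0$, then on each sphere
\begin{equation}\label{weak}
 \langle\phi_{ss}+b\phi_s,\zeta\rangle=\mathcal E(\phi,\zeta)\qquad\text{for all }\zeta\in H^1(\mathbb S^4).
\end{equation}

\subsection{The index of the linearized operator}
The next lemma is the central computation.

\begin{lem}\label{lem:index}
There is $\beta>2$ such that $Q_\beta\geq0$ on a subspace of $H^1(\mathbb S^4)$ of codimension at most $18$.
\end{lem}

\begin{proof}
Let $\mathcal Z$ be the span of the eigenfunctions of $Q_2$ with nonpositive eigenvalue. This space is finite dimensional, consists of $C^1$ functions, and is invariant under $SO(3)$ and under $x\mapsto-x$. We have $Q_2\leq0$ on $\mathcal Z$, and $Q_2\geq\Lambda\|\cdot\|^2$ on its orthogonal complement for some $\Lambda>0$. So it suffices to prove $\dim\mathcal Z\leq18$.

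Let $(\pi_\ell,\mathcal H_\ell)$ be the irreducible representation of $SO(3)$ of dimension $2\ell+1$. A function of type $\ell$ is a sum of terms $\langle\pi_\ell(g)v(\theta),\xi\rangle$, where $\xi$ runs through an orthonormal basis of $\mathcal H_\ell$ and each $v$ takes values in the space $\mathcal H_\ell^{\mathcal K}$ of $\mathcal K$-fixed vectors. Up to a positive factor, $Q_2$ is the sum of the integrals
\[
 \int\big(|v'|^2+\langle Uv,v\rangle\big)p\,d\theta,\qquad U=\sum_jB_jJ_j^2-10-2c .
\]
Here $J_j^2=-d\pi_\ell(X_j)^2\geq0$ and $\sum_jJ_j^2=\ell(\ell+1)$. The map $x\mapsto-x$ sends $v(\theta)$ to $\pi_\ell(g_0)v(-\theta)$, where $g_0$ is the quarter turn about the third axis. By separating even and odd functions, we may restrict the integrals to $(0,\pi/6)$.

We use Picone's inequality in the following form. Suppose that $U$ has nonpositive off-diagonal entries in some orthonormal basis. Let $\Psi$ be smooth on $[0,\pi/6]$ with positive components on $(0,\pi/6]$, and put $\mathcal M\Psi=-p^{-1}(p\Psi')'+U\Psi$. Then
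\[
 p(v_i')^2\geq\Big(\frac{p\Psi_i'v_i^2}{\Psi_i}\Big)'-\frac{(p\Psi_i')'}{\Psi_i}v_i^2,\qquad
 \langle Uv,v\rangle\geq\sum_i\frac{(U\Psi)_i}{\Psi_i}v_i^2 .
\]
The boundary terms vanish at $\pi/6$, where $p=0$. They vanish at $0$ provided that, for each $i$, either $\Psi_i(0)>0=\Psi_i'(0)$, or $\Psi_i(0)=v_i(0)=0<\Psi_i'(0)$. In that case
\begin{equation}\label{picone}
 \int_0^{\pi/6}\big(|v'|^2+\langle Uv,v\rangle\big)p\,d\theta\geq\sum_i\int_0^{\pi/6}\frac{(\mathcal M\Psi)_i}{\Psi_i}\,v_i^2\,p\,d\theta .
\end{equation}

\smallskip
\emph{Step 1: an element of $\mathcal Z$ which vanishes on $\{\theta=0\}$ is zero.} Discard the terms involving $X_j$, and apply the scalar form of \eqref{picone} on each half interval, with $U=-10-2c$ and $\Psi=\sin3\theta$. For $\sigma=\sin\theta>0$,
\[
 \mathcal M\Psi=8\sin3\theta-c\,\mu(\sigma)=\frac{128\sigma^3}{1+4\sigma^2}>0 .
\]
So $Q_2$ is positive on every nonzero $C^1$ function vanishing on $\{\theta=0\}$, which proves the claim.

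\smallskip
For the next two steps, put $\tau=\sqrt3\tan\theta\in(0,1)$ and $z=\tau^2$. Then
\[
 c=\frac{24(1-z)}{3+5z},\qquad 3(1-z)\leq c\leq8(1-z),
\]
\[
 (B_1,B_2,B_3)=\Big(1+\frac z3\Big)\Big(\frac1{(1-\tau)^2},\ \frac1{(1+\tau)^2},\ \frac{1+c}4\Big).
\]
Since $(1+c)(1+\tau)^2\geq(4-3z)(1+3z)\geq4$, the smallest of the three is $B_2$.

\smallskip
\emph{Step 2: $\mathcal Z$ has no component with $\ell\geq5$.} We show that $U>0$. If $\ell\geq6$, then $(1+\tau)^2\leq\frac32+3z$ gives
\[
 \sum_jB_jJ_j^2\geq42B_2\geq\frac{28(3+z)}{3+6z}>\frac{78+2z}{3+5z}=10+2c .
\]
The strict inequality is $252+504z+140z^2>234+474z+12z^2$.

Let $\ell=5$. A $\mathcal K$-fixed vector has only even weights about each axis. The weight zero does not occur, because that weight vector is reversed by the half turn about another axis. Thus $J_j^2\geq4$ for each $j$, and $\sum_jB_jJ_j^2\geq4B_1+22B_2+4B_3$. By H\"older's inequality,
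\[
 4B_1+22B_2\geq\frac4{(1-\tau)^2}+\frac{22}{(1+\tau)^2}\geq\frac{(4^{1/3}+22^{1/3})^3}{4}>17\geq9+c .
\]
As $4B_3\geq1+c$, we again obtain $U>0$.

\smallskip
\emph{Step 3: $\mathcal Z$ has no component with $\ell=4$.} The space $\mathcal H_4^{\mathcal K}$ has an orthonormal basis $E_0,E_2,E_4$ with $J_3^2E_i=i^2E_i$ and $\pi_4(g_0)E_i=(-1)^{i/2}E_i$. The operator $J_1^2-J_2^2$ changes the weight by two, with the standard matrix element $\frac12\sqrt{(4-i)(5+i)(3-i)(6+i)}$ between the weights $i$ and $i+2$. After a choice of signs of the $E_i$, we get
\[
 J_1^2+J_2^2=20-J_3^2,\qquad
 J_1^2-J_2^2=-\begin{pmatrix}0&\sqrt{180}&0\\ \sqrt{180}&0&\sqrt{28}\\0&\sqrt{28}&0\end{pmatrix}.
\]
Since $B_1>B_2$, the off-diagonal entries of $U$ are nonpositive. Write
\begin{align*}
 \Psi&=\cos^2\theta\,\big(\xi_0E_0+\sqrt{5/4}\,\xi_2E_2+\sqrt{35}\,\xi_4E_4\big),\\
 \mathcal M\Psi&=R_0E_0+\sqrt{5/4}\,R_2E_2+\sqrt{35}\,R_4E_4 ,
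\end{align*}
with $\xi_i$ functions of $\tau$. We have $-p'/p=(1+c+\frac8{1-z})\tan\theta$, and the change of variables gives
\begin{align*}
 R_i={}&-(3+z)\xi_i''+\Big(3+c+\frac8{1-z}\Big)\tau\xi_i'-\Big(4+2c+\frac4{1-z}-\frac{(1+c)i^2}4\Big)\xi_i\\
 &+\frac{(1+z)(20-i^2)\xi_i-2\tau T_i}{(1-z)^2},
\end{align*}
where primes now denote $d/d\tau$, and $T_0=15\xi_2$, $T_2=12\xi_0+28\xi_4$, $T_4=\xi_2$.

For an even function we have $v_2(0)=0$. We take
\[
 (\xi_0,\xi_2,\xi_4)=\big(30-21z+9z^2,\ \tau(36-12z),\ 2+4z\big).
\]
Substituting, and using $c\leq8(1-z)$ and $c(4+16z)\geq32(1-z)$, we find
\begin{align*}
 R_0&=486-396z-36z^2-c(60-18z^2)\geq6+84z-36z^2>0,\\
 R_2/\tau&=48+\frac{56}{1-z}-24cz\geq56,\\
 R_4&=-32+16z+\frac8{1-z}+c(4+16z)\geq\frac8{1-z}-16z>0 .
\end{align*}
For an odd function we have $v_0(0)=v_4(0)=0$. We take
\[
 (\xi_0,\xi_2,\xi_4)=\big(\tau(22-10z),\ 16,\ \tau(3+z)\big),
\]
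and obtain
\begin{align*}
 R_0/\tau&=158+10z+\frac{48}{1-z}-c(22+10z)\geq30,\\
 R_2&=136+\frac8{1-z}-16c\geq16,\\
 R_4/\tau&=-25+3z+\frac8{1-z}+c(9+5z)\geq\frac8{1-z}+27(1-z)-25>0 .
\end{align*}
In both cases \eqref{picone} applies, so $Q_2$ is positive on nonzero $C^1$ functions of type $4$.

\smallskip
By these three steps, restriction embeds $\mathcal Z$ into the functions of type $\ell\leq3$ on the orbit $\{\theta=0\}=SO(3)/\mathcal K$. The dimensions of $\mathcal H_\ell^{\mathcal K}$ for $\ell=0,1,2,3$ are $1,0,2,1$. Hence $\dim\mathcal Z\leq1+2\cdot5+7=18$.
\end{proof}

\subsection{Decay of linearized solutions}
Equation \eqref{G0} is invariant under rigid motions and under the addition of affine functions. So $L$ annihilates the space
\[
 \mathcal J=\{\,l(x)+(a+Ax)\cdot Dw(x):\ l\text{ affine},\ a\in\R^5,\ A\in\mathfrak{so}(5)\,\}.
\]
Its homogeneous parts of degrees $0,1,2$ have dimensions $1,10,7$. Indeed, the linear functions are odd, while the derivatives of $w$ are even and linearly independent. Also $\mathfrak{so}(5)=\mathfrak{so}(3)\oplus\mathcal H_3$ as a representation of $SO(3)$, and $w$ is not radial, so $Ax\cdot Dw\equiv0$ exactly when $A\in\mathfrak{so}(3)$. Thus $\dim\mathcal J=18$, which matches the bound in Lemma \ref{lem:index}.

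\begin{lem}\label{lem:decay}
Let $\phi\in C^2(B_1\setminus\{0\})$ satisfy $L\phi=0$ and $|\phi|\leq1$. Then there is $\phi_0\in\mathcal J$ such that
\[
 |\phi-\phi_0|\leq C_0|x|^\beta\qquad\text{for }0<|x|\leq\tfrac14,
\]
where $\beta>2$ is given by Lemma \ref{lem:index} and $C_0$ is independent of $\phi$.
\end{lem}

\begin{proof}
On $H^1(\mathbb S^4)\times L^2(\mathbb S^4)$ consider the symmetric bilinear form $\mathcal B$ whose quadratic form is
\[
 (\zeta,\zeta')\longmapsto\|\zeta'-\beta\zeta\|^2+Q_\beta(\zeta,\zeta).
\]
It is nonnegative on a subspace of codimension at most $18$.

Let $r^d\zeta\in\mathcal J$ be homogeneous of degree $d\in\{0,1,2\}$. By \eqref{weak}, $\mathcal E(\cdot,\zeta)=d\langle\cdot,(d+b)\zeta\rangle$. Hence, for any solution $\phi$,
\begin{equation}\label{pair}
 \mathcal B\big((\phi,\phi_s),(\zeta,d\zeta)\big)=(d-\beta)\langle\phi_s+(d+b)\phi,\zeta\rangle .
\end{equation}
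By \eqref{weak} again, the $s$-derivative of the right-hand side is $d$ times itself. So \eqref{pair} is a constant multiple of $e^{ds}$.

Let $\mathcal Y$ be the span of the pairs $(\zeta,d\zeta)$. Taking $\phi\in\mathcal J$ homogeneous in \eqref{pair}, we see that pairs of different degrees are $\mathcal B$-orthogonal. On pairs of degree $d$, the form $\mathcal B$ is $(d-\beta)\langle(2d+b)\zeta,\zeta\rangle$, which is negative definite. Thus $\mathcal Y$ is a negative definite subspace of dimension $18$. It follows that $\mathcal B\geq0$ on the $\mathcal B$-orthogonal complement of $\mathcal Y$, since otherwise there would be a negative definite subspace of dimension $19$.

Choose $\phi_0\in\mathcal J$ so that, for $\chi=\phi-\phi_0$, the pair $(\chi,\chi_s)$ is $\mathcal B$-orthogonal to $\mathcal Y$ at $r=\frac12$. Interior estimates bound $\phi_0$ by a universal constant. By \eqref{pair}, the orthogonality holds for all $r<1$. Put
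\[
 I(s)=\|\chi\|^2,\qquad J(s)=\langle\chi,\chi_s\rangle+\tfrac12\langle b\chi,\chi\rangle .
\]
Then \eqref{weak} gives $J'=\|\chi_s\|^2+\mathcal E(\chi,\chi)$, and so
\[
 J'-2\beta J=\mathcal B\big((\chi,\chi_s),(\chi,\chi_s)\big)\geq0 .
\]
Therefore $J\leq Ce^{2\beta s}$ for $r\leq\frac12$. Since $b\geq3$, this implies $I'+3I\leq Ce^{2\beta s}$. As $I$ is bounded, we may integrate $(e^{3s}I)'$ from $-\infty$ to get $I\leq Ce^{2\beta s}$. Interior estimates on annuli turn this into the pointwise bound.
\end{proof}

\subsection{Proof of Theorem \ref{stable}}
Fix $\vartheta\in(0,\frac18)$ with $C_0(2\vartheta)^\beta\leq\vartheta^2/2$. We claim that the following holds for all sufficiently small $\delta>0$. If $u\in C^2(B_1)$ satisfies
\begin{equation}\label{close}
 |u-w|\leq\delta,\qquad|G(D^2u)|\leq\delta^2\qquad\text{in }B_1,
\end{equation}
then there are $x_*\in B_\vartheta$, $O\in SO(5)$ and an affine function $l_*$ such that
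\[
 \tilde u(x)=\vartheta^{-2}\big(u(x_*+\vartheta Ox)-l_*(x)\big)
\]
also satisfies \eqref{close}. The second inequality for $\tilde u$ is automatic.

Suppose that the claim fails for functions $u_j$ and numbers $\delta_j\to0$, and put $\phi_j=(u_j-w)/\delta_j$. These functions belong to $W^{2,\infty}_{\rm loc}$ and satisfy $|\phi_j|\leq1$. They solve linear uniformly elliptic equations with right-hand sides bounded by $\delta_j$. By the Krylov--Safonov estimate, a subsequence converges locally uniformly in $B_1$ to a function $\phi$.

Away from the origin $w$ is smooth, and $\delta_j^{-1}G(D^2w+\delta_jM)\to\tr(DG_0(D^2w)M)$ locally uniformly in $x$ and $M$. So $\phi$ is a viscosity solution of $L\phi=0$ in $B_1\setminus\{0\}$. The coefficients are locally Lipschitz there, hence $\phi$ is a classical solution. Let $\phi_0=l+(a+Ax)\cdot Dw$ be given by Lemma \ref{lem:decay}, and put
\[
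 w_j(x)=w(e^{\delta_jA}x+\delta_ja)+\delta_jl(x).
\]
Since $w\in C^{1,1}$, we have $w_j=w+\delta_j\phi_0+O(\delta_j^2)$. For large $j$ this gives
\[
 \sup_{B_{2\vartheta}}|u_j-w_j|\leq\delta_j\big(C_0(2\vartheta)^\beta+o(1)\big)\leq\delta_j\vartheta^2 .
\]
The claim thus holds for $u_j$, with $O=e^{-\delta_jA}$ and $x_*=-\delta_jOa$. This contradiction proves the claim.

Now fix $\delta<1$ as in the claim, smaller than the distance in $C^0(B_1)$ from $w$ to the polynomials of degree at most two. Let $\delta_0=\delta^2$, and suppose that $u$ is as in the theorem. Iterating the claim gives functions
\[
 \vartheta^{-2j}\big(u(x_j+\vartheta^jO_jx)-l_j(x)\big),\qquad|x_j|\leq\tfrac17,
\]
all within $\delta$ of $w$ on $B_1$. Since $D^2u$ is uniformly continuous on $\overline B_{1/2}$, their distance to the polynomials of degree at most two tends to zero. This contradicts the choice of $\delta$. \qed

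\section{Proof of Theorem \ref{main}}\label{sec:flow}

Fix $n\geq5$ and put $R=800n$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, with $\chi=1$ on $[0,R]$, $\chi=0$ on $[3R,\infty)$ and $|\chi'|\leq1/R$. Let $\psi_\eps$ be the mollification of $\psi$ by an even kernel supported in $[-\eps,\eps]$. On $\Sym(n)$ define
\[
 G(M)=\tr M+\chi(|M|)\tr\psi(M),\qquad G_\eps(M)=\tr M+\chi(|M|)\tr\psi_\eps(M).
\]
The eigenvalues of $DG$ and $DG_\eps$ lie in $[0.99,9.01]$. The function $G_\eps$ is smooth, $G_\eps(0)=0$, and $|G_\eps-G|\leq8n\eps$. For a $5\times5$ matrix $M$ we write $G(M)$ for $G(M\oplus0)$. Since $\psi(0)=0$, this operator satisfies the hypotheses of Theorem \ref{stable}.

\subsection{A parabolic consequence of stability}

\begin{lem}\label{lem:par}
There are no sequences of smooth functions $u_j,m_j$, defined on domains exhausting $\R^5\times[0,1]$, with the following properties:
\begin{itemize}
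\item[(a)] $|m_j|\leq A$ for a constant $A$, and the $m_j$ are equicontinuous on $\overline B_1\times[\frac12,1]$;
\item[(b)] for some functions $b_j$ with values in $[1,10n]$, we have locally uniformly
\[
 u_j(\cdot,0)\to w,\qquad\partial_tu_j-m_j\to0,\qquad G(D^2u_j)-b_jm_j\to0 .
\]
\end{itemize}
\end{lem}

\begin{proof}
Suppose that such sequences exist, and fix $\Lambda>1$. On $B_\Lambda\times[0,1]$ the function $\phi_j=u_j-w$ satisfies $|\phi_j|\leq A+1$ for large $j$. Since $G(D^2w)=0$, it is a strong solution of
\[
 a_j^{ik}D_{ik}\phi_j-b_j\partial_t\phi_j=o(1),
\]
where the eigenvalues of $a_j$ lie in $[0.99,9.01]$. The function $|x|^2+100t$ is a strict supersolution of this operator. The maximum principle gives
\[
 |\phi_j|\leq(A+1)\Lambda^{-2}(|x|^2+100t)+o(1).
\]
As $\Lambda$ is arbitrary, $u_j\to w$ locally uniformly.

It follows that $\int_{t_1}^{t_2}m_j(x,t)\,dt\to0$ for all $x,t_1,t_2$. By equicontinuity, $m_j\to0$ uniformly on $\overline B_1\times[\frac12,1]$. At $t=1$ we thus have $u_j\to w$ and $G(D^2u_j)\to0$ uniformly on $B_1$. This contradicts Theorem \ref{stable}.
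\end{proof}

\subsection{The curvature function}
We may assume that $\eta$ is small. Write $H=\sum_i\kappa_i$ and $\mathbf1=(1,\dots,1)$, and regard vectors as diagonal matrices. For $\kappa\in\Gamma_+$, define $f_\eps(\kappa)>0$ by
\begin{equation}\label{def:f}
 G_\eps\Big(\frac1\eps\Big(\frac{n\kappa}{f_\eps(\kappa)}-\mathbf1\Big)\Big)=0 .
\end{equation}
As a function of the unknown $f_\eps\in(0,\infty)$, the left-hand side has negative derivative and decreases from $+\infty$ to $G_\eps(-\mathbf1/\eps)<0$. So $f_\eps$ is well defined and smooth. It satisfies Assumption \ref{assum}, because
\begin{equation}\label{df}
 \frac{\partial f_\eps}{\partial\kappa_i}=\frac{f_\eps\,\partial_iG_\eps}{\sum_j\kappa_j\,\partial_jG_\eps}>0 .
\end{equation}
In particular $n\kappa_1\leq f_\eps\leq n\kappa_n$. From $|\psi_\eps|\leq8$ and the choice of $\chi$ we also get
\begin{equation}\label{fH}
 |H-f_\eps|\leq8\eps f_\eps,\qquad f_\eps=H\quad\text{on }\{\kappa_n-\kappa_1>6R\eps\kappa_n\}.
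\end{equation}
Indeed, on the last set the argument of $G_\eps$ in \eqref{def:f} has norm greater than $3R$.

Let $d(\kappa)=|n\kappa/H-\mathbf1|$. Take a smooth function $\chi_0$ with $\chi_0=0$ on $[0,\frac18]$ and $\chi_0=1$ on $[\frac14,\infty)$, and set
\[
 f=f_\eps+\chi_0(d/\eta)\,(f_0-H).
\]
For $\eps$ small compared with $\eta$, \eqref{fH} shows that $f=f_0$ on $\{d\geq\eta/4\}$. This set contains $\{\kappa_n\geq(1+\eta)\kappa_1\}$. Moreover $f=f_\eps$ on $\{d\leq\eta/8\}$.

By symmetry and homogeneity, $f_0-H$ vanishes to second order on the umbilic ray. So on $\{d\leq\eta/4\}$ the second term of $f$ has gradient $O(\eta)$. On the same set, \eqref{df} lies within a factor $1+\eta$ of the interval $[0.99/9.01,\,9.01/0.99]$. Hence $\frac1{10}\leq\partial f/\partial\kappa_i\leq10$ there, and $f$ has all the properties stated in Theorem \ref{main}.

\subsection{The pinching estimate}
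Regard $S$ as a round sphere centered at the origin of $\R^5\oplus\R^{n-4}$, and let $x:S\to\R^5$ be the projection. The group $SO(n-4)$ acts on the second factor, and this action extends to $N$. It is trivial when $n=5$. For every $n\ge5$, invariant functions are functions of $x$ near a point where $x=0$.

The smooth invariant functions $P(x)/\sqrt{|x|^2+\eps^4}$ are within $\eps^4/2$ of $w(x)$, and their $C^2(S)$ norms are less than a constant $K_0$ independent of $\eps$. Let $\mathcal U_\eps$ be the set of graphs of $\rho_0=-\eps k\varphi$, where $\varphi$ is smooth and invariant, and
\[
 \|\varphi\|_{C^2(S)}<K_0,\qquad\sup_S|\varphi-w(x)|<\eps^3 .
\]
This set is nonempty and has the openness asserted in the theorem. By uniqueness, the flow preserves the symmetry. Put
\[
 V=(nk)^{-\alpha},\qquad t_\eps=\frac{k\eps^2}{\alpha V}.
\]
From now on, constants are independent of $\eps$ and of $M_0\in\mathcal U_\eps$.

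\begin{lem}\label{lem:pinch}
There are constants $K,C$ such that the following holds for small $\eps$ and $M_0\in\mathcal U_\eps$. For $t\in[0,T)\cap[0,t_\eps]$, the hypersurface $M_t$ is the graph of a function $\rho$ over $S$, and
\[
 |\kappa_i-k|\leq K\eps,\qquad\|\rho\|_{C^2(S)}\leq C\eps,\qquad|\rho-\rho_0|\leq C\eps^2 .
\]
\end{lem}

\begin{proof}
By \eqref{graph}, $|\kappa_i-k|\leq C_1\eps$ initially. Let $K>C_1$ be chosen below. Consider the largest subinterval starting at $0$ on which $M_t$ is a graph with
\begin{equation}\label{boot}
 \|\rho-\rho_0\|_{C^1}\leq\eps,\qquad|\kappa_i-k|\leq K\eps .
\end{equation}
It is enough to improve both bounds. If $\eps$ is small depending on $K$, then on this interval $\kappa_i\in[k/2,2k]$ and $f=f_\eps$. The zero order terms in \eqref{ev:speed} and \eqref{ev:h} are then bounded independently of $K$ and $\eps$. Since $t_\eps=O(\eps^2)$, the maximum principle applied to \eqref{ev:speed} gives
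\begin{equation}\label{speed}
 |F-nk|\leq(nC_1+1)\eps .
\end{equation}

In particular $\kappa_1\leq F/n\leq k+(C_1+1)\eps$. By \eqref{fH}, there is $K_1>C_1$, independent of $K$, such that $F=H$ near every Weingarten map that occurs with $\kappa_n\geq k+K_1\eps$. There $\ddot F=0$, and the term with $\Phi''$ in \eqref{ev:h} is nonpositive. So $\max\kappa_n$ grows at a bounded rate whenever it exceeds $k+K_1\eps$. Hence $\kappa_n\leq k+(K_1+1)\eps$.

By \eqref{fH} and \eqref{speed} we have $H\geq nk-C\eps$. Therefore $\kappa_1\geq H-(n-1)\kappa_n\geq k-K_2\eps$, with $K_2$ independent of $K$. Taking $K>\max\{K_1+1,K_2\}$ improves the second bound in \eqref{boot}.

Now \eqref{graph} and \eqref{speed} give $|\nabla^2\rho|\leq C\eps$ and $|\partial_t\rho-V|\leq C\eps$. Thus $|\rho-\rho_0-Vt|\leq C\eps^3$, and interpolation yields $\|\rho-\rho_0\|_{C^1}\leq C\eps^2$. This improves the first bound.
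\end{proof}

\subsection{Formation of the singularity}
We claim that, for small $\eps$, every $M_0\in\mathcal U_\eps$ has $T\leq t_\eps$. Otherwise there are $\eps=\eps_j\to0$ and solutions which are smooth on $[0,t_\eps]$. Using $x$ as a coordinate near a point of $\{x=0\}$, define for $t\in[0,1]$
\[
 u(x,t)=\frac{Vt_\eps t-\rho(\eps x,t_\eps t)}{k\eps^3},\qquad
 m(x,t)=\frac{V-F^{-\alpha}(\eps x,t_\eps t)}{\alpha V\eps}.
\]
We check the hypotheses of Lemma \ref{lem:par}. All error terms below are uniform for $x$ in compact sets.

By \eqref{speed}, $m$ is bounded by a fixed constant. In the graph parametrization, \eqref{ev:speed} is a linear uniformly parabolic equation for $\Phi$. Its coefficients and its inhomogeneous term are bounded by Lemma \ref{lem:pinch}. After rescaling, $m$ solves an equation of the same kind with inhomogeneous term $O(\eps)$. The Krylov--Safonov estimate gives (a).

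The homogeneity of $w$ gives $u(\cdot,0)=w+O(\eps)$. The second formula in \eqref{graph} gives $\partial_tu=m+O(\eps)$. In the region considered we have $\rho=O(\eps^2)$ and $|\nabla\rho|=O(\eps)$, and the Hessian of $\rho$ on $S$ is $-k\eps(D^2u\oplus0)+O(\eps^2)$. If $\lambda_i$ are the eigenvalues of $D^2u\oplus0$, then \eqref{graph} and the definition of $m$ show that
\[
 \kappa_i=k(1+\eps\lambda_i)+O(\eps^2),\qquad F=nk(1+\eps m)+O(\eps^2).
\]
Hence $\eps^{-1}(n\kappa_i/F-1)=\lambda_i-m+O(\eps)$. Inserting this in \eqref{def:f}, we obtain
\[
 G\big((D^2u\oplus0)-mI\big)=O(\eps).
\]
By the mean value theorem, $G(D^2u)=b\,m+O(\eps)$ with $b\in[0.99n,9.01n]$. So (b) holds as well, and Lemma \ref{lem:par} gives a contradiction. This proves the claim.

Fix a sufficiently small $\eps$ and let $\mathcal U=\mathcal U_\eps$. Assertions (i) and (ii) follow from the claim and Lemma \ref{lem:pinch}. Suppose that $\rho(\cdot,t)$ were bounded in $C^{2,\gamma}(S)$ on $[0,T)$ for some $\gamma\in(0,1)$. Since $\partial_t\rho$ is bounded, interpolation would make $\nabla^2\rho$ H\"older continuous in time as well. The equation for $\rho$ is smooth and uniformly parabolic on the compact range given by Lemma \ref{lem:pinch}. The Schauder estimates would then bound all derivatives near $T$, and the solution would extend beyond $T$. So every $C^{2,\gamma}$ norm is unbounded, which implies (iii). \qed

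\subsection{Proof of Corollary \ref{flat}}
Let $\widehat G=G_\eps$. Let $\tilde w$ be a periodic $C^{1,1}$ function on $\R^5$ which equals $w$ near the origin. Consider smooth periodic data $u_0$, depending only on the first five variables, with $\|u_0\|_{C^2}<K_0$ and $\sup|u_0-\tilde w|<\eps^3$. For a suitable $K_0$ independent of $\eps$, mollification shows that such data exist.

The function $u_t$ solves a linear uniformly parabolic equation, so it is bounded independently of $\eps$. For a unit vector $e$, the function $u_{ee}$ solves the heat equation on the open set where $|u_{ee}|>3R$. By the maximum principle, $D^2u$ is bounded as long as $u$ is smooth.

Suppose that such solutions were smooth on $[0,\eps^2]$ for a sequence $\eps\to0$. Then the functions $\eps^{-2}u(\eps x,\eps^2t)$ and their time derivatives would satisfy (a) and (b) of Lemma \ref{lem:par} with $b_j=1$, by the Krylov--Safonov estimate and $|G-G_\eps|\leq8n\eps$. This is impossible. So for small $\eps$ all these solutions become singular by time $\eps^2$. \qed

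\end{document}
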